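\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\DeclareMathOperator{\conv}{conv}

\title{There are quadratically many 5-holes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A $5$-hole of a planar point set is a convex pentagon spanned by the set with none of its points inside. We give a short proof that $n$ points in general position always determine $\Omega(n^2)$ $5$-holes. This implies the $\Omega(n^{20/11})$ bound of Astudillo-Marbán and Solé-Pi~\cite{AS}, and it is tight up to the constant factor. The proof uses only the crossing lemma and the fact that any ten points determine a $5$-hole.
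\end{abstract}
\maketitle

\section{Introduction}

Let $P$ be a finite set of points in the plane in \textit{general position}, that is, with no three on a line. A polygon with vertices in $P$ is \textit{empty} if its interior misses $P$, and an empty convex $k$-gon is called a \textit{$k$-hole}.

Erd\H{o}s~\cite{Erdos} asked whether $k$-holes are unavoidable in large point sets. They are for $k=5$, by a theorem of Harborth~\cite{Harborth}, and for $k=6$, by work of Nicolás~\cite{Nicolas07} and Gerken~\cite{Gerken}. Horton~\cite{Horton} showed that they can be avoided for $k\geq7$.

Write $h_k(P)$ for the number of $k$-holes of $P$, and $h_k(n)$ for its minimum over all sets of $n$ points in general position. Both $h_3(n)$ and $h_4(n)$ have long been known to grow quadratically~\cite{BF,KM}. For pentagons, Bárány and Valtr~\cite{BV} proved that $h_5(n)\leq1.0207n^2+o(n^2)$, and the answer to the following question has been conjectured to be positive (see~\cite[Problem~2]{AS}).

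\begin{problem}\label{prob}
Is $h_5(n)=\Omega(n^2)$?
\end{problem}

The first superlinear bound, $h_5(n)=\Omega(n(\log n)^{4/5})$, was obtained with the help of a computer by Aichholzer et al.~\cite{ABH}. It was greatly improved in 2026.

\begin{theorem}[Astudillo-Marbán and Solé-Pi~\cite{AS}]\label{thm:AS}
For some absolute constant $c>0$, the inequality $h_5(n)\geq cn^{20/11}$ holds whenever $n\geq10$.
\end{theorem}

Independently, Nicolás~\cite{Nicolas26} proved that $h_5(n)=\Omega(n^{3/2})$.

\subsection{The result and future work}

We give a simpler proof of Theorem~\ref{thm:AS}, which also settles Problem~\ref{prob}.

\begin{theorem}\label{thm:main}
For some absolute constant $c>0$, the inequality
\[h_5(n)\geq cn^2\]
holds whenever $n\geq10$.
\end{theorem}

The starting point is the same as in~\cite{AS} and~\cite{Nicolas26}: there are $\Omega(n^2)$ empty triangles that share two vertices with a $5$-hole. The difficulty is that one $5$-hole may serve many triangles. In~\cite{AS} this is handled by a prioritized assignment of holes to points, two structural propositions about that assignment, a case analysis on eleven points and a separate count of ``long'' holes. We replace all of these steps by one application of the crossing lemma (Proposition~\ref{prop:tail}).

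Several ingredients come from earlier work. The material of Section~\ref{sec:first} is essentially in~\cite[Section~2]{AS}, and we prove it in full. Counting the triangles edge by edge, and locating the troublesome ones on a convex chain in front of the edge, is the approach of~\cite[Theorems~1 and~4]{Nicolas26}. Pairs of edges that bound an empty wedge, called facing edges below, were studied by Pinchasi, Radoičić and Sharir~\cite{PRS}. What is new is Proposition~\ref{prop:tail}, which exploits the symmetry of this relation. Its use of the crossing lemma follows Székely~\cite{Szekely} and, for convex chains, Dey~\cite{Dey}. The final summation is modeled on the proof of Beck's theorem~\cite{Beck}.

We do not address the question of Bárány and Károlyi~\cite{BK} of whether $h_3(n)\geq(1+\epsilon)n^2$ for some $\epsilon>0$ and all large $n$, nor the growth of $h_6(n)$. Both are natural next targets for the method.

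\subsection{Preliminaries and notation}

All point sets are in general position. An \textit{edge} is an ordered pair $e=(a,b)$ of distinct points of $P$, drawn as the segment $\overline{ab}$. We write $e^+$ for the open half-plane to the left of the line directed from $a$ to $b$, and put $P_e=P\cap e^+$. Two segments \textit{cross} if they meet in a single point interior to both. The angle $\measuredangle apb\in[0,2\pi)$ is measured counterclockwise from the ray $\overrightarrow{pa}$ to the ray $\overrightarrow{pb}$.

We use two elementary facts. In the second, a segment counts as a polygon with one side.
\begin{itemize}
\item[(A)] If $D$ is a convex region, then every hole of $P\cap D$ is a hole of $P$.
\item[(B)] At most two sides of a convex polygon have exactly one endpoint in a given half-plane.
\end{itemize}
We also use two classical results.

\begin{theorem}[Harborth~\cite{Harborth}]\label{thm:harborth}
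Every set of $10$ points in general position has a $5$-hole.
\end{theorem}

\begin{theorem}[Crossing lemma~\cite{ACNS,Leighton}]\label{thm:crossing}
Among any $N\geq4n$ segments spanned by $n$ points in general position, at least $N^3/(64n^2)$ pairs cross.
\end{theorem}

Recall that the latter follows by applying the bound $N-3n$, given by Euler's formula, to a random subset in which each point is kept with probability $4n/N$.

\subsection*{Organization of the paper}
Section~\ref{sec:first} relates empty triangles to $5$-holes and deals with sets that have many points in convex position. Section~\ref{sec:facing} studies facing edges. The two are combined in Section~\ref{sec:main}.

\section{A first bound}\label{sec:first}

We begin with a version of the second part of~\cite[Theorem~2.1]{AS}. The two lemmas behind it will be used again in Section~\ref{sec:main}.

\begin{theorem}\label{thm:convex}
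If $P$ contains $m$ points in convex position, then $m\leq20+30\sqrt{h_5(P)}$.
\end{theorem}

Call an edge \textit{marked} if its endpoints are vertices of a common $5$-hole. There are at most $20h_5(P)$ marked edges. An \textit{apex} of an edge $e=(a,b)$ is a point $p\in P_e$ such that $\triangle pab$ is empty. The argument for the next lemma is that of~\cite[Lemma~2.2]{AS}.

\begin{lemma}\label{lem:many}
Every point $p\in P$ is an apex of at least $|P|/20-1$ marked edges.
\end{lemma}

\begin{proof}
Take a line through $p$ and no other point of $P$. One of its sides contains at least $(|P|-1)/2$ points. Sort these by angle around $p$, and form $\lfloor(|P|-1)/20\rfloor\geq|P|/20-1$ disjoint blocks of ten consecutive points. It suffices to find in each block two vertices $a,b$ of a common $5$-hole such that $\triangle pab$ is empty.

Suppose that the block $p_1,\dots,p_{10}$ has no such pair. By~(A), the holes of a set formed by $p$ and a run of consecutive points are holes of $P$. Theorem~\ref{thm:harborth} gives a $5$-hole in $\{p,p_1,\dots,p_9\}$. By our assumption it uses neither $p$ nor two consecutive points, so its vertices are $p_1,p_3,p_5,p_7,p_9$. In the same way, $p_2,p_4,p_6,p_8,p_{10}$ are the vertices of a $5$-hole. Hence no triangle $\triangle pp_ip_{i+2}$ is empty, and the point inside it must be $p_{i+1}$. The angularly sorted path $p_1p_2p_3p_4p_5$ therefore bulges towards $p$ at each inner vertex, so it is a convex chain. Its points form a $5$-hole that uses $p_1$ and $p_2$, a contradiction.
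\end{proof}

Let $p$ be an apex of $e=(a,b)$, and suppose that $P_e\neq\{p\}$. List $a$, $b$ and the points of $P_e\setminus\{p\}$ in counterclockwise cyclic order around $p$. A point of $e^+$ between the rays $\overrightarrow{pa}$ and $\overrightarrow{pb}$ lies in $\triangle pab$, so $b$ comes immediately after $a$. The order thus reads
\[\dots,\ q,\ a,\ b,\ r,\ \dots\qquad\text{with }q,r\in P_e\,.\]
Put $\theta=\measuredangle qpr$, or $\theta=2\pi$ if $q=r$. The open angle of size $\theta$ from $\overrightarrow{pq}$ to $\overrightarrow{pr}$ contains no point of $P_e$. We call the apex $p$ \textit{narrow} if $\theta<\pi$. Otherwise, and also when $P_e=\{p\}$, we call it \textit{wide}.

\begin{lemma}\label{lem:narrow}
There are at most $5h_5(P)$ pairs $(e,p)$ in which $p$ is a narrow apex of $e$.
\end{lemma}

\begin{proof}
Given such a pair, consider the pentagon $pqabr$ formed by the triangles $\triangle pqa$, $\triangle pab$ and $\triangle pbr$. Its interior lies in $e^+$ and in the open angle above, so it is empty. All its angles are smaller than $\pi$: at $p$ because $\theta<\pi$, at $q$ and $r$ because these are angles of triangles, and at $a$ and $b$ because $p,q,r\in e^+$. So it is a $5$-hole, in which $e$ is a side directed counterclockwise and $p$ is the opposite vertex. Each $5$-hole arises in this way from at most five pairs.
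\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:convex}]
Let $Q$ be the set of $m$ points, and assume that $m\geq20$. By~(A), we may discard the points of $P$ outside $\conv Q$. By Lemma~\ref{lem:many}, there are at least $m(m/20-1)$ pairs $(e,p)$ in which $e$ is marked and $p\in Q$ is an apex of $e$.

If both neighbors of $p$ on the polygon $\conv Q$ lie in $e^+$, then $\theta$ is at most the interior angle of this polygon at $p$, so $p$ is narrow. By~(B), each edge thus has at most two wide apexes in $Q$. With Lemma~\ref{lem:narrow}, this gives
\[m(m/20-1)\leq5h_5(P)+2\cdot20h_5(P)\,,\]
and so $(m-20)^2\leq900h_5(P)$.
\end{proof}

\section{Properties of facing edges}\label{sec:facing}

It remains to control wide apexes in general. We say that two edges $e$ and $f$ \textit{face} each other if
\[f\subset e^+,\qquad e\subset f^+\qquad\text{and}\qquad P\cap e^+\cap f^+=\emptyset\,.\]
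This relation is symmetric. Let $d(e)$ be the number of edges that face $e$. If $f$ faces $e$, then the endpoints of $f$ lie in $P_e$, no point of $P_e$ lies to the left of $f$, and the reverse of $f$ does not face $e$. Hence \textit{the edges facing $e$ are distinct sides of the convex polygon $\conv P_e$}.

\begin{lemma}\label{lem:wide}
Every edge $e$ has at most $2d(e)+1$ wide apexes.
\end{lemma}

\begin{proof}
We may assume that $e=(a,b)$ has at least two apexes. We show that every wide apex $p$ is then an endpoint of an edge facing $e$. Let $q$, $r$ and $\theta$ be as in Section~\ref{sec:first}. Since $\theta\geq\pi$, no point of $P_e$ lies to the left of $(p,q)$ or to the left of $(r,p)$.

Let $s$ be another apex of $e$. The points $a,b,s$ appear counterclockwise around $p$, and $p$ is outside the empty triangle $\triangle sab$. Hence $\measuredangle spb<\pi$ or $\measuredangle aps<\pi$. In the first case $\measuredangle qpb\leq\measuredangle spb<\pi$, so $a$ and $b$ lie to the left of $(p,q)$, and $(p,q)$ faces $e$. In the second case $\measuredangle apr\leq\measuredangle aps<\pi$, and likewise $(r,p)$ faces $e$.
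\end{proof}

The next lemma is a weak form of the familiar fact that the convex hulls of subsets cut off by half-planes behave like pseudo-disks.

\begin{lemma}\label{lem:four}
For any two edges $e$ and $e'$, there are at most four crossing pairs $(f,f')$ in which $f$ faces $e$ and $f'$ faces $e'$.
\end{lemma}

\begin{proof}
As $f'$ crosses $f$, one endpoint of $f'$ lies in $f^+$. This endpoint is not in $e^+$, because $f$ faces $e$. The crossing point lies on $f\subset e^+$, so the other endpoint of $f'$ is in $e^+$. Thus $f'$ is a side of $\conv P_{e'}$ with exactly one endpoint in $e^+$, and~(B) leaves at most two choices for it. By symmetry, there are at most two choices for $f$.
\end{proof}

We can now show that few edges face many others.

\begin{proposition}\label{prop:tail}
Let $n=|P|$ and $C=2^{11}$. For every positive integer $k$, at most $C(n+n^2/k^2)$ edges $e$ satisfy $d(e)\geq2k$.
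\end{proposition}

\begin{proof}
Build a set $U$ of edges greedily, starting from $U=\emptyset$. As long as some edge of $P$ faces at least $k$ edges outside $U$, add exactly $k$ of these to $U$. The process stops after $t=|U|/k$ steps, and then
\begin{equation}\label{eq:greedy}
\text{every edge of $P$ faces fewer than $k$ edges outside $U$.}
\end{equation}

Edges added in the same step are sides of a convex polygon, so they do not cross. By Lemma~\ref{lem:four}, $U$ therefore has at most $4\binom t2\leq2|U|^2/k^2$ crossing pairs. It also spans at least $|U|/2$ distinct segments. By Theorem~\ref{thm:crossing}, either $|U|<8n$ or
\[\frac{(|U|/2)^3}{64n^2}\leq\frac{2|U|^2}{k^2}\,.\]
In both cases $|U|\leq2^{10}(n+n^2/k^2)$.

Let $R$ be the set of edges $e\notin U$ with $d(e)\geq2k$. By~\eqref{eq:greedy}, each edge of $R$ faces more than $k$ edges of $U$, while each edge of $U$ faces fewer than $k$ edges of $R$. Since facing is symmetric, $|R|\leq|U|$. So at most $2|U|$ edges satisfy $d(e)\geq2k$.
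\end{proof}

\section{Proof of the main theorem}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $|P|=n\geq10$ and $h=h_5(P)$. Let $M$ be the set of marked edges, so that $|M|\leq20h$. We count the pairs $(e,p)$ in which $p$ is an apex of $e\in M$. Lemma~\ref{lem:many} bounds their number from below, and Lemmas~\ref{lem:narrow} and~\ref{lem:wide} bound it from above:
\begin{equation}\label{eq:count}
\frac{n^2}{20}-n\ \leq\ 5h+\sum_{e\in M}\bigl(2d(e)+1\bigr)\ \leq\ 65h+4\sum_{e\in M}\left\lfloor\frac{d(e)}2\right\rfloor.
\end{equation}

Let $m$ be the largest size of a subset of $P$ in convex position. Every edge $e$ has $d(e)\leq m$, because the edges facing it are sides of $\conv P_e$. Put $K=160C$. Using $|M|\leq20h$ for $k\leq K$ and Proposition~\ref{prop:tail} for $k>K$, we get
\[\sum_{e\in M}\left\lfloor\frac{d(e)}2\right\rfloor=\sum_{k=1}^{m}\bigl|\{e\in M:d(e)\geq2k\}\bigr|\leq20Kh+Cnm+\frac{Cn^2}{K}\,.\]
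We substitute this in~\eqref{eq:count}. Since $4C/K=1/40$, and $m\leq20+30\sqrt h$ by Theorem~\ref{thm:convex}, the result is
\[\frac{n^2}{40}\leq(65+80K)\,h+120C\,n\sqrt h+(80C+1)\,n\,.\]
As $C$ and $K$ are absolute constants, there are $c>0$ and $n_0$ such that this forces $h\geq cn^2$ for all $n\geq n_0$. For $10\leq n<n_0$ we have $h\geq1$ by Theorem~\ref{thm:harborth} and~(A), so it suffices to take $c\leq n_0^{-2}$ as well.
\end{proof}

\end{document}
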